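\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sL}{\mathscr L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\dimtot}{\mathrm{dimtot}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

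\title[Deligne's regularity criterion for \'etale sheaves]{Deligne's regularity criterion for \'etale sheaves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $\ell$-adic local system on a smooth open subset of a normal projective variety in characteristic $p$ is tame as soon as it is tame in codimension one, provided that $p$ exceeds a constant multiple of its rank. For the complement of a singular divisor in a smooth variety, we give an explicit bound, which is optimal up to a factor $10$. No bound is needed for hyperplane arrangements or for cones over smooth projective varieties. It follows that local systems of small rank on the reduction modulo $p$ of the smooth locus of a normal complex projective variety come from the topological fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

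\subsection{}
In 1970, Deligne showed that the regularity of an integrable connection on a smooth complex variety can be tested in codimension one. If the connection is regular at the generic points of the boundary divisors of a single normal compactification, however singular, then it is regular on every curve (\cite[II, 4.1]{De}).

In characteristic $p>0$, tame ramification of \'etale sheaves plays the role of regularity. When the boundary is a divisor with normal crossings in a smooth variety, the analogue of Deligne's criterion follows from Abhyankar's lemma (\cite{GM,SGA1}). For other boundaries it is false. This failure has led to stronger definitions of tameness, which test all curves or all normal compactifications (\cite{Sc,KS}). The purpose of this article is to find the range in which the criterion remains true.

\subsection{}\label{deftame}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $\Lambda$ a finite field of characteristic $\ell\neq p$. By a {\it local system}, we mean a locally constant and constructible \'etale sheaf of $\Lambda$-modules. Let $X$ be a normal $k$-variety, $U$ a smooth dense open subset of $X$ and $\sF$ a local system on $U$.

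We say that $\sF$ is {\it tame in codimension one on} $X$ if it is tamely ramified at the generic point of every prime divisor of $X$. We say that $\sF$ is {\it tame on} $X$ if it is tamely ramified at every discrete valuation of $k(X)/k$ having a center on $X$. When $X$ is proper, the second condition implies that the restriction of $\sF$ to every curve is tame (\cite[Theorem 4.4]{KS}).

\subsection{}
The two conditions agree if the monodromy group has order prime to $p$. They also agree if $X$ is smooth and the monodromy group is nilpotent, by Zariski-Nagata purity (cf. \cite{Sc}). This covers sheaves of rank $1$ when $X$ is smooth.

On the other hand, for $p$ odd, the cover of $\bA^p$ defined by the general monic polynomial of degree $p$ is tame along the discriminant, while every separable extension of degree $p$ of $k((t))$ is a pull-back of it. In this well-known example, the rank and the singularities both grow with $p$. We know of no previous answer to the following question, even in rank $2$ on the projective plane.

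\begin{question}\label{question}
Fix the dimension of a normal projective variety $X$, the degrees of $X$ and of its boundary divisor, and the rank of $\sF$. Does tameness in codimension one imply tameness when $p$ is large enough? If so, how large must $p$ be?
\end{question}

Notice that fixing the rank does not prevent $p$ from dividing the order of the monodromy group. Our first theorem answers the first part affirmatively, with a bound linear in the rank.

\begin{theorem}[{cf. Theorem \ref{uniform}}]\label{introA}
For all positive integers $n$ and $d$, there is a constant $c(n,d)$ with the following property. Assume that $X$ is a normal projective variety of dimension $n$ and degree at most $d$, and that the divisorial part of $X-U$ has degree at most $d$. If $\sF$ has rank $r$, is tame in codimension one on $X$, and if
\begin{equation*}
p>c(n,d)\cdot r,
\end{equation*}
then $\sF$ is tame on $X$.
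\end{theorem}

The constant $c(n,d)$ comes from resolution of singularities in characteristic $0$, and we do not compute it. When $X$ is smooth and a log resolution (\ref{logres}) is given, we answer the second part up to an absolute constant.

\begin{theorem}[{cf. Theorem \ref{main} and Proposition \ref{sharp}}]\label{introB}
Assume that $X$ is smooth and that $X-U$ is a reduced divisor $B$. Let $\pi:Y\to X$ be a log resolution and $N\geq1$ a bound for the multiplicities of $\pi^*B$. If $\sF$ has rank $r$, is tame in codimension one on $X$, and if
\begin{equation*}
p>rN,
\end{equation*}
then $\sF$ is tame on $X$.

For every $p\geq 5$ and every even divisor $r$ of $p-1$, this becomes false on a smooth surface if $p>rN$ is replaced by $10p>rN$.
\end{theorem}

For two classes of homogeneous singularities, the criterion holds in every characteristic and every rank.

\begin{theorem}[{cf. Theorem \ref{arrangement} and Theorem \ref{cone}}]\label{introC}
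Tameness in codimension one on $X$ implies tameness on $X$ in the following cases:
\begin{itemize}
\item[(1)] $X$ is smooth and $X-U$ is \'etale locally a union of hyperplanes;
\item[(2)] $X$ is an \'etale neighborhood of the vertex of the cone over a polarized smooth projective variety of positive dimension, and $U$ is the complement of the vertex.
\end{itemize}
\end{theorem}

\subsection{}
We outline the proof of Theorem \ref{introB}. The Swan divisor $S$ of $\sF$ on $Y$ is effective and exceptional, and its coefficients are at most $rN$ by a theorem of Hu and Yang (\cite{HY}). When the rank and the Swan conductor are less than $p$, wild inertia acts through Artin-Schreier characters whose pole orders are prime to $p$ (Proposition \ref{small}). The product of their leading terms is a rational section of $\sO_Y(S)|_E$, for each component $E$ of $S$.

The main step is to show that this section has no poles (Theorem \ref{positive}). We compute the large slopes of $\sF$ on curves highly tangent to $E$, including their constant terms, and compare them with Hu's upper bound (\cite{Hu}). A non-zero effective exceptional divisor cannot have such a section on all of its components, so $S=0$.

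For Theorem \ref{introC}, we pull back by maps that are purely inseparable on the space of directions and tame of large degree along each line. They multiply the Swan conductor on a line by a large number, while an upper bound for it stays fixed. The use of tame covers of large degree to remove a bounded error appears in \cite{Ach} and \cite{Hu}, the latter attributing it to Saito.

\subsection{}
For a non-proper variety, Grothendieck's specialization theorem concerns only the tame fundamental group (\cite[XIII]{SGA1}). Similarly, the results of Bhatt, Gabber and Olsson on the reduction of singularities modulo $p$ concern prime-to-$p$ quotients (\cite{BGO}). If $X-U$ has codimension at least $2$, tameness in codimension one is an empty condition. Theorem \ref{introA} then gives a specialization theorem with no assumption on the ramification.

\begin{corollary}[{cf. \ref{proofspec}}]\label{spec}
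Let $U$ be the smooth locus of a normal complex projective variety. There are a model of $U$ over a finitely generated subring $A\subseteq\bC$ and a constant $c$ with the following property. For every homomorphism from $A$ to an algebraically closed field $k$ of characteristic $p>0$, every $\ell\neq p$ and every $r<p/c$, each continuous representation
\begin{equation*}
\pi_1(U_k)\longrightarrow \mathrm{GL}_r(\overline{\bQ}_\ell)
\end{equation*}
factors through $\pi_1^{\mathrm t}(U_k)$, which is a quotient of the profinite completion of $\pi_1(U(\bC))$. In particular, it is trivial if $U(\bC)$ is simply connected.
\end{corollary}

\subsection{}
Theorem \ref{positive} has several predecessors. In rank $1$, the section it produces is essentially the residue of Kato's refined Swan conductor (\cite{Ka1,Ka2}). On surfaces, its numerical consequence is closely related to Kedlaya's subharmonicity of Swan conductors (\cite{Ke1}). For connections, Andr\'e gave an algebraic proof of Deligne's criterion (\cite{An}), and Kedlaya proved that the irregularity defines a nef divisor on the Riemann-Zariski space (\cite{Ke2}). Our argument follows the same principle: irregularity is too positive to be supported on an exceptional locus.

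The comparison between the stronger notions of tameness has recently been carried further, without resolution of singularities, by H\"ubner and Temkin (\cite{HT}, see also \cite{AHLS}). Those notions involve infinitely many valuations or points of higher codimension. The hypothesis of Theorem \ref{introA} involves only the boundary divisors of a given compactification.

\subsection{}
After fixing notation in \S2, we collect the results from ramification theory that we need in \S3. In \S4, we describe Galois modules whose rank and Swan conductor are less than $p$. The positivity of the Swan divisor is established in \S5 and is applied to Question \ref{question} in \S6. The examples showing sharpness are built in \S7. The homogeneous case is treated in \S8.

\section{Notation}

\subsection{}
We keep the fields $k$ and $\Lambda$ of \ref{deftame}. A variety is an integral separated scheme of finite type over a field. We enlarge $\Lambda$ freely, since this changes neither tameness nor conductors, and we fix a non-trivial character $\psi:\bF_p\to\Lambda^\times$. For a function $f$ on an $\bF_p$-scheme, $\sL(f)$ is the local system of rank $1$ attached to $\psi$ and to the torsor $z^p-z=f$.

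\subsection{}
For a henselian discrete valuation field $K$ of characteristic $p$, we write $G_K\supseteq I_K\supseteq P_K$ for its absolute Galois group, inertia group and wild inertia group. The valuation $\ord$ on a separable closure is normalized by $\ord(K^\times)=\mathbb Z$. A {\it $G_K$-module} is a finite dimensional continuous representation of $G_K$ over $\Lambda$. It is {\it tame} if $P_K$ acts trivially. Tameness is preserved by arbitrary extensions of henselian discrete valuation fields.

\subsection{}\label{logres}
Let $X$ and $U$ be as in \ref{deftame}. A {\it log resolution} is a projective birational morphism $\pi:Y\to X$ from a smooth variety, which is an isomorphism over $U$ and such that $Y-U$ is a divisor with simple normal crossings.

If $\sF$ is tame in codimension one on such a $Y$, then it is tame on $X$. Indeed, a valuation with a center on $X$ has a center on $Y$. By Abhyankar's lemma, $\sF$ is trivialized \'etale locally on $Y$ by a Kummer cover of degree prime to $p$ (\cite[XIII, 5.2]{SGA1}).

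\section{Swan conductors and restriction to curves}

\subsection{}\label{AS}
Let $K$ be a henselian discrete valuation field of characteristic $p$ and $M$ a $G_K$-module. The logarithmic ramification filtration of Abbes and Saito (\cite{AS1}) is a filtration of $G_K$ by closed normal subgroups. It assigns a non-negative rational {\it slope} to each irreducible constituent of $M|_{P_K}$. The Swan conductor $\sw_KM$ is the sum of the slopes, weighted by the dimensions. The non-logarithmic filtration defines the total dimension $\dimtot_KM$ in the same way. We use the following properties.
\begin{itemize}
\item[(i)] We have $\sw_KM\leq\dimtot_KM$. The module $M$ is tame if and only if $\sw_KM=0$, and then $\dimtot_KM=\dim M$ (\cite[3.7, 3.15]{AS1}).
\item[(ii)] Restriction to a finite tame extension of ramification index $e$ multiplies the slopes by $e$. For a perfect residue field, the slopes are the classical upper ramification breaks (\cite[3.15]{AS1}).
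\item[(iii)] The Swan conductor is an integer (\cite[3.4.3]{Xi}).
\item[(iv)] For an integer $n\geq0$, a character $G_K\to\mathbb Z/p^a\mathbb Z$ has slope at most $n$ if and only if it is the Artin-Schreier-Witt class of a vector $(g_0,\dots,g_{a-1})$ with $p^{a-1-j}\,\ord(g_j)\geq -n$ for all $j$ (\cite[3.2]{Ka1} and \cite[9.12]{AS2}).
\end{itemize}

\subsection{}
Let $Y$ be a smooth $k$-variety, $D=\sum_iD_i$ a reduced divisor and $\sF$ a local system on $Y-D$. We write $\sw_{D_i}\sF$ and $\dimtot_{D_i}\sF$ for the invariants of $\sF$ over the henselization of $Y$ at the generic point of $D_i$, and we put
\begin{equation*}
\SW_Y(\sF)=\sum_i\sw_{D_i}\sF\cdot D_i,\qquad \DT_Y(\sF)=\sum_i\dimtot_{D_i}\sF\cdot D_i.
\end{equation*}

\begin{theorem}[{\cite[Theorem 4.2]{HY}}]\label{thmHY}
Let $h:Z\to Y$ be a morphism of smooth $k$-varieties whose image is not contained in $D$. Then $\DT_Z(h^*\sF)\leq h^*\DT_Y(\sF)$.
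\end{theorem}

\begin{theorem}[{\cite[Proposition 6.2]{Hu}}]\label{thmHu}
Assume that $D$ has simple normal crossings. Let $C$ be a smooth connected $k$-curve, $g:C\to Y$ a morphism whose image is not contained in $D$, and $c\in g^{-1}(D)$. If $m_i$ is the multiplicity of $g^*D_i$ at $c$, then
\begin{equation}\label{huineq}
\sw_c(g^*\sF)\leq\sum_im_i\cdot\sw_{D_i}\sF.
\end{equation}
\end{theorem}

\begin{theorem}[{Deligne and Laumon, \cite[2.1.1]{La}}]\label{thmDL}
Let $T$ be an excellent Noetherian $k$-scheme, $C\to T$ a smooth separated relative curve, $Z\subseteq C$ a closed subscheme finite and flat over $T$, and $\sG$ a local system of rank $r$ on $C-Z$. Then the function
\begin{equation*}
t\longmapsto\sum_{z\in Z_{\bar t}}\big(\sw_z(\sG|_{C_{\bar t}})+r\big)
\end{equation*}
is constructible and lower semi-continuous on $T$. Here $\bar t$ is the spectrum of an algebraic closure of $k(t)$.
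\end{theorem}

\subsection{}\label{hubc}
The inequality \eqref{huineq} also holds, with the same right-hand side, for a curve $C$ over an algebraically closed extension $\kappa$ of $k$. To see this, shrink $C$ so that $g^{-1}(D)=\{c\}$, and spread out $(C,c,g)$ over a $k$-variety $T$ whose function field lies in $\kappa$. After shrinking $T$, the multiplicities $m_i$ are constant on $T$, and so is the Swan conductor by Theorem \ref{thmDL}. It remains to apply Theorem \ref{thmHu} to a closed fiber.

\begin{lemma}\label{constant}
Let $\kappa_0\subseteq\kappa$ be fields of characteristic $p$, with $\kappa$ algebraically closed. A $G_{\kappa_0((y))}$-module is tame if and only if its restriction to $G_{\kappa((y))}$ is tame.
\end{lemma}

\begin{proof}
Let $\kappa_1$ be the algebraic closure of $\kappa_0$ in $\kappa$. The compositum $\kappa_1\cdot\kappa_0((y))$ is purely inseparable over the maximal unramified extension of $\kappa_0((y))$. It is henselian, with completion $\kappa_1((y))$. Hence $G_{\kappa_1((y))}=I_{\kappa_0((y))}$.

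Every finite separable extension of $\kappa_1((y))$ is defined by an Eisenstein polynomial, which stays irreducible over $\kappa((y))$. Therefore $G_{\kappa((y))}\to I_{\kappa_0((y))}$ is surjective, and so is the induced map of $p$-Sylow subgroups.
\end{proof}

\section{Galois modules with small Swan conductor}

\subsection{}
Throughout this section, $K$ is a henselian discrete valuation field of characteristic $p$. The next proposition takes the place of the Levelt-Turrittin decomposition of a connection.

\begin{proposition}\label{small}
Let $M$ be a $G_K$-module of dimension $r<p$ with $\sw_KM<p$. After enlarging $\Lambda$, there are a finite Galois extension $L/K$ of degree prime to $p$ and elements $f_1,\dots,f_h\in L^\times$, with $h\leq r$, such that:
\begin{itemize}
\item[(a)] $M$ and $\sL(f_1)\oplus\cdots\oplus\sL(f_h)\oplus\Lambda^{r-h}$ are isomorphic as representations of $P_K$;
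\item[(b)] each $s_i=-\ord(f_i)$ is positive and is a $p$-adic unit, and $\sum_is_i=\sw_KM$;
\item[(c)] the product $\nu=f_1\cdots f_h$ lies in $K$.
\end{itemize}
\end{proposition}

\begin{proof}
The group $P_K$ acts through a finite $p$-group, whose absolutely irreducible representations in characteristic $\ell$ have $p$-power dimension. Since $r<p$, we may assume that $M|_{P_K}$ is a sum of characters. Let $\chi_1,\dots,\chi_h$ be the non-trivial ones, repeated according to multiplicity, and let $s_i>0$ be their slopes. Then $\sum_i s_i=\sw_KM$. The group $G_K$ permutes these characters by $(\sigma\chi)(g)=\chi(\sigma^{-1}g\sigma)$, preserving multiplicities and slopes.

Fix one of them, say $\chi$, of slope $s$. Its stabilizer contains $P_K$. It is thus the Galois group of a tame extension $K_\chi/K$, whose degree $d\leq r$ is the size of the orbit of $\chi$. Let $e\leq d$ be its ramification index.

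The $\chi$-isotypic part of $M$ is stable under $G_{K_\chi}$ and has some dimension $b<p$. Its determinant restricts to $\chi^b$ on $P_K$. As $b$ is prime to $p$, a suitable power of this determinant is a character $\widetilde\chi$ of $G_{K_\chi}$ of $p$-power order that extends $\chi$. By \ref{AS}(ii) and (iii), its slope is an integer $n$ with
\begin{equation}\label{numerator}
0<n=es\leq ds\leq\sw_KM<p.
\end{equation}

View $\widetilde\chi$ as taking values in $\mathbb Z/p^a\mathbb Z$, through an embedding of this group in $\Lambda^\times$ that extends $\psi$. Represent it by a Witt vector $(g_0,\dots,g_{a-1})$ over $K_\chi$ as in \ref{AS}(iv). Since $n<p$, the entries $g_0,\dots,g_{a-2}$ are integral. We have
\begin{equation*}
(g_0,\dots,g_{a-1})=(g_0,\dots,g_{a-2},0)+(0,\dots,0,g_{a-1}),
\end{equation*}
and the first summand defines an unramified character. Hence $\chi$ is the restriction to $P_K$ of $\sL(f_\chi)$, where $f_\chi=g_{a-1}$. By \ref{AS}(iv) again, $f_\chi$ has a pole of order exactly $n$ in $K_\chi$. So $-\ord(f_\chi)=n/e=s$, which is a $p$-adic unit because $n$ and $e$ are less than $p$.

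Make this choice for one character in each orbit, and put $f_{\sigma\chi}=\sigma(f_\chi)$ for $\sigma\in G_K$. This is well defined since $f_\chi\in K_\chi$, and $\sL(f_{\sigma\chi})$ restricts to $\sigma\chi$ on $P_K$. The elements $f_i=f_{\chi_i}$ satisfy (a) and (b). Their product is fixed by $G_K$, which gives (c).

Finally, let $L$ be the fixed field of the kernel of the action of $G_K$ on the set of the $\chi_i$. It contains all the $f_i$, and its degree divides $r!$, which is prime to $p$.
\end{proof}

\section{Positivity of the Swan divisor}

\subsection{}\label{convergent}
Let $F$ be a complete discrete valuation field of characteristic $p$. The ring $F\{\tau\}$ of power series with positive radius of convergence is a henselian discrete valuation ring, with uniformizer $\tau$ and residue field $F$. We write $F(\{\tau\})$ for its fraction field. It is the filtered union, over $0<\rho<1$, of the rings $R_\rho(F)$ of Laurent series that have a pole of finite order at $0$ and converge for $0<|\tau|\leq\rho$.

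Every finite tame extension of $F(\{\tau\})$ is contained in $F'(\{\tau^{1/e}\})$, for some finite Galois extension $F'/F$ and some $e$ prime to $p$.

\begin{theorem}\label{positive}
Let $Y$ be a smooth $k$-variety, $D$ a divisor with simple normal crossings, $\sF$ a local system of rank $r<p$ on $Y-D$, and $S=\SW_Y(\sF)$. If $E$ is a component of $D$ with $0<\sw_E\sF<p$, then
\begin{equation*}
H^0(E,\sO_Y(S)|_E)\neq0.
\end{equation*}
\end{theorem}

\begin{proof}
Put $s=\sw_E\sF$, and let $K$ be the fraction field of the henselization of $Y$ at the generic point of $E$. Apply Proposition \ref{small} to $\sF|_K$, and keep its notation $L,f_i,s_i,\nu$. Since $\nu\in K$ has order $-s$, it generates $\sO_Y(S)$ over this henselization. Its reduction is a non-zero rational section of $\sO_Y(S)|_E$. As $E$ is smooth, it suffices to show that this section is regular at the generic point $\zeta$ of each prime divisor $Z$ of $E$.

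Choose a regular system of parameters $(t,x)$ of $\sO_{Y,\zeta}$ such that $t$ defines $E$. If a second component $E'$ of $D$ passes through $\zeta$, take for $x$ an equation of $E'$ and put $s'=\sw_{E'}\sF$. Otherwise put $s'=0$. Let $u\in k(E)^\times$ be the residue class of $t^s\nu$. Since $t^{-s}x^{-s'}$ generates $\sO_Y(S)$ at $\zeta$, we have to prove that
\begin{equation}\label{goal}
\ord_Z(u)+s'\geq0.
\end{equation}

\smallskip\noindent{\it Step 1: curves tangent to $E$.}
Complete $(t,x)$ to \'etale coordinates $(t,x,x_3,\dots,x_n)$ on a neighborhood of $\zeta$. Let $\kappa$ be an algebraic closure of $k(\zeta)$ and $z$ the corresponding closed point of $Y_\kappa$. Completing the surface $\{x_j=x_j(z),\ j\geq3\}$ at $z$ gives a local homomorphism
\begin{equation}\label{slice}
\sO_{Y,\zeta}\longrightarrow\kappa[[x,t]].
\end{equation}
It is flat, since it sends a regular system of parameters to a regular system of parameters. Put $F=\kappa((x))$ and $\cK=F(\{t\})$. Then \eqref{slice} induces an extension $K\subseteq\cK$ of henselian discrete valuation fields. On the residue fields, the valuation of $F$ extends the valuation $\ord_Z$ of $k(E)$.

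For $m\geq1$, let $C_m$ be the curve $t=x^m$ in this surface. It is smooth at $z$, with uniformizer $x$. By \ref{hubc},
\begin{equation}\label{upper}
\sw_z(\sF|_{C_m})\leq ms+s'.
\end{equation}

\smallskip\noindent{\it Step 2: decomposition on a punctured disc.}
The extension $L\cK/\cK$ is Galois of degree prime to $p$. It becomes unramified after adjoining a root of $t$ of order prime to $p$. Moreover, every Galois extension of $F$ of degree prime to $p$ is generated by a root of $x$. Hence, for some $e$ prime to $p$,
\begin{equation*}
L\subseteq F_0(\{\tau\}),\qquad\text{where }\ \tau=t^{1/e},\quad y=x^{1/e},\quad F_0=\kappa((y)).
\end{equation*}
Write
\begin{equation*}
f_i=\tau^{-n_i}(c_i+O(\tau)),\qquad c_i\in F_0^\times,\qquad a_i=\ord_y(c_i).
\end{equation*}
The integers $n_i=es_i$ are positive and prime to $p$. Since $\prod_if_i=\nu$, we have
\begin{equation}\label{sums}
\sum_in_i=es\qquad\text{and}\qquad\sum_ia_i=e\cdot\ord_Z(u).
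\end{equation}

The elements $x$ and $t$ are invertible in $R_\rho(F_0)$, so \eqref{slice} defines a morphism $\Spec(R_\rho(F_0))\to Y-D$. For small $\rho$, the ring $R_\rho(F_0)$ also contains the $f_i$. Its spectrum then carries two local systems: the pull-back of $\sF$, and
\begin{equation*}
\sG=\sL(f_1)\oplus\cdots\oplus\sL(f_h)\oplus\Lambda^{r-h}.
\end{equation*}
By Proposition \ref{small}(a), they become isomorphic over a finite tame extension of $F_0(\{\tau\})$. Having chosen $e$ sufficiently divisible, we may take this extension to be $F'(\{\tau\})$, with $F'/F_0$ finite and Galois (\ref{convergent}). This field is the filtered union of the rings $R_\rho(F')$. So the two local systems are isomorphic over $R_\rho(F')$ for some $\rho$. We now fix $e$, $F'$ and $\rho$.

\smallskip\noindent{\it Step 3: the slopes on $C_m$.}
For large $m$, evaluation at $\tau=y^m$ defines compatible homomorphisms $R_\rho(F_0)\to F_0$ and $R_\rho(F')\to F'$. Let $M_m$ and $M'_m$ be the $G_{F_0}$-modules obtained from $\sF$ and $\sG$ by this evaluation. Since $t$ is sent to $x^m$, the module $M_m$ is the restriction of $\sF|_{C_m}$ to the tame extension $F_0/F$. Hence
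\begin{equation}\label{tamebc}
\sw_{F_0}M_m=e\cdot\sw_z(\sF|_{C_m}).
\end{equation}

The modules $M_m$ and $M'_m$ are isomorphic on $G_{F'}$. Choose $b\geq 0$ such that the upper ramification group $G_{F_0}^v$ lies in $G_{F'}$ for all $v>b$. Then $M_m$ and $M'_m$ have the same slopes greater than $b$, with the same multiplicities. The number $b$ does not depend on $m$.

For large $m$, the element $f_i(y^m)\in F_0$ has a pole of order $mn_i-a_i>b$. Since $p\nmid n_i$, this order is divisible by $p$ for exactly one class of $m$ modulo $p$. There are only $h<p$ indices $i$, so we can choose a large $m$ for which all the $mn_i-a_i$ are prime to $p$. For this $m$, the character $\sL(f_i(y^m))$ has slope $mn_i-a_i$. By \eqref{sums},
\begin{equation}\label{lower}
\sw_{F_0}M_m\geq\sum_i(mn_i-a_i)=e\,\big(ms-\ord_Z(u)\big).
\end{equation}
Combining \eqref{upper}, \eqref{tamebc} and \eqref{lower} gives $ms-\ord_Z(u)\leq ms+s'$, which is \eqref{goal}.
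\end{proof}

\section{Criterion for tameness in large characteristic}

\subsection{}
We first recall a form of the negativity lemma of birational geometry (cf. \cite[Lemma 3.39]{KM}), with a proof valid in every characteristic.

\begin{lemma}\label{negativity}
Let $\pi:Y\to X$ be a projective birational morphism of smooth $k$-varieties and $S$ a non-zero effective divisor on $Y$ all of whose components are exceptional. Then $H^0(E,\sO_Y(S)|_E)=0$ for some component $E$ of $S$.
\end{lemma}

\begin{proof}
Let $\xi$ be a generic point of the image of $S$, and make the base change to $\Spec(\sO_{X,\xi})$. The remaining components of $S$ lie in the closed fiber and are projective over $k(\xi)$.

Let $H$ be the divisor on $Y$ of a non-zero element of the maximal ideal of $\sO_{X,\xi}$. It has a non-exceptional component. Its support contains the closed fiber, which is connected and meets every non-empty closed subset. So the support of $H$ is connected.

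Let $\lambda>0$ be the least rational number such that $T=\lambda H-S$ is effective. The support of $T$ is the union of some, but not all, of the components of $H$, and the omitted ones are components of $S$. By connectedness, an omitted component $E$ meets the support of $T$. Then $T|_E$ is a non-zero effective $\bQ$-divisor that is $\bQ$-linearly equivalent to $-S|_E$.

A non-zero section of $\sO_Y(S)|_E$ would therefore give a non-zero effective principal divisor on the integral projective $k(\xi)$-scheme $E$. This is impossible.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth $k$-variety, $B$ a reduced divisor, $\pi:Y\to X$ a log resolution for $U=X-B$, and $N\geq1$ a bound for the multiplicities of $\pi^*B$. Let $\sF$ be a local system of rank $r$ on $U$ that is tame in codimension one on $X$. If $p>rN$, then $\sF$ is tame on $X$.
\end{theorem}

\begin{proof}
Put $S=\SW_Y(\sF)$. Since $\sF$ is tame in codimension one on $X$, every component of $S$ is exceptional, and $\DT_X(\sF)=rB$. By \ref{AS}(i) and Theorem \ref{thmHY},
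\begin{equation*}
S\leq\DT_Y(\sF)\leq r\cdot\pi^*B.
\end{equation*}
So every coefficient of $S$ is at most $rN<p$, and also $r<p$. By Theorem \ref{positive}, $\sO_Y(S)|_E$ has a non-zero section for every component $E$ of $S$. Lemma \ref{negativity} then forces $S=0$. We conclude by \ref{logres}.
\end{proof}

\begin{lemma}\label{boundedres}
For all positive integers $n$ and $\delta$, there is an integer $N(n,\delta)\geq1$ with the following property. If $p>N(n,\delta)$, every reduced divisor $B$ of degree at most $\delta$ in $\bP^n_k$ has a log resolution $\pi$ such that the multiplicities of $\pi^*B$ are at most $N(n,\delta)$.
\end{lemma}

\begin{proof}
Effective divisors of degree at most $\delta$ in $\bP^n$ are parametrized by a scheme $T$ of finite type over $\mathbb Z$. We prove the assertion for the geometric points of each closed subset $T'$ of $T$, by Noetherian induction. We may assume that $T'$ is integral. If it lies over a prime number, it is enough to take $N$ larger than this prime.

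Otherwise, Hironaka's theorem gives a log resolution over the function field of $T'$. It spreads out over a dense open subset of $T'$ to a family of log resolutions with bounded multiplicities. The induction hypothesis applies to the complement of this open subset.
\end{proof}

\begin{theorem}\label{uniform}
Let $X$ be a normal projective $k$-variety of dimension $n\geq1$ and degree at most $d$. Let $U$ be a smooth dense open subset such that the divisorial part $W$ of $X-U$ has degree at most $d$. Let $\sF$ be a local system of rank $r\geq1$ on $U$ that is tame in codimension one on $X$. If
\begin{equation*}
p>d\cdot N(n,d^2)\cdot r,
\end{equation*}
then $\sF$ is tame on $X$.
\end{theorem}

\begin{proof}
Choose a finite linear projection $f=(x_0:\dots:x_n):X\to\bP^n$. Its degree $d'=\deg X$ is less than $p$, so it is generically \'etale. Choose a linear form $z$ such that $z/x_0$ generates $k(X)$ over $k(\bP^n)$. The minimal polynomial of $z$ over $k[x_0,\dots,x_n]$ is monic and homogeneous of degree $d'$. Its discriminant $\Delta$ is a non-zero form of degree $d'(d'-1)$.

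Away from $\Delta=0$, the hypersurface defined by this polynomial is \'etale over $\bP^n$. It is therefore normal there, and isomorphic to $X$. So $f$ is \'etale over the complement $V$ of the reduced divisor
\begin{equation*}
B=\{\Delta=0\}\cup f(W),
\end{equation*}
which has degree at most $d^2$.

The complement of $U$ in the smooth variety $f^{-1}(V)$ has codimension at least $2$. By purity, $\sF$ extends to $f^{-1}(V)$. Its direct image $\sG$ is a local system of rank $rd'$ on $V$.

The wild inertia group at a point of codimension one of $\bP^n$ is a pro-$p$ group, so it fixes each of the $d'<p$ sheets of $f$. It thus acts on $\sG$ through the wild inertia groups at points of codimension one of $X$, and these act trivially on $\sF$. Hence $\sG$ is tame in codimension one on $\bP^n$.

By Lemma \ref{boundedres} and Theorem \ref{main}, $\sG$ is tame on $\bP^n$. Every discrete valuation of $k(X)/k$ restricts to one of $k(\bP^n)/k$, and $\sF$ is generically a direct summand of $f^*\sG$. Therefore $\sF$ is tame on $X$.
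\end{proof}

\subsection{}\label{proofspec}{\it Proof of Corollary} \ref{spec}.
Let $X$ be the given normal projective variety, of dimension $n$ and degree $d$. We may assume that $n\geq1$. Choose $A$, smooth over $\mathbb Z$, and models $U_A\subseteq X_A$ with the following properties:
\begin{itemize}
\item the geometric fibers of $X_A$ are normal varieties of dimension $n$ and degree $d$;
\item the complement of $U_A$ has codimension at least $2$ in every fiber;
\item $U_A$ is the complement of a relative divisor with simple normal crossings in a smooth projective $A$-scheme.
\end{itemize}
The last property yields a surjective specialization map from the profinite completion of $\pi_1(U(\bC))$ to $\pi_1^{\mathrm t}(U_k)$ (\cite[XIII, 2.10]{SGA1}).

Put $c=d\cdot N(n,d^2)$. A continuous representation of rank $r<p/c$ stabilizes a lattice over the integer ring of a finite extension of $\bQ_\ell$. Its reduction modulo the maximal ideal is tame by Theorem \ref{uniform}. The kernel of reduction is a pro-$\ell$ group, so the wild inertia groups act trivially on the lattice as well. \hfill$\Box$

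\section{Sharpness of the bound}

\subsection{}
Throughout this section, $p\geq5$. Let $R$ be the henselization of $k[y]$ at the origin. Choose a supersingular value $\lambda_0\in k$ of the Legendre parameter, and let $\cE$ be the Legendre elliptic curve over $R$ with parameter $\lambda=\lambda_0+y$. Its Hasse invariant has a simple zero at $y=0$ (\cite{Ig}).

On the quotients by $\pm1$, the Verschiebung $\mathsf V:\cE^{(p)}\to\cE$ induces a finite morphism $\varphi:\bP^1_R\to\bP^1_R$ of degree $p$ that fixes $\infty$. Its special fiber is purely inseparable. Its generic fiber is \'etale away from $0,1,\lambda,\infty$, where the inertia groups have order at most $2$.

\begin{proposition}\label{sharp}
Let $r$ be an even divisor of $p-1$ and $a=(p-1)/r$. Let $B\subseteq\bA^2$ be the curve
\begin{equation*}
y\,x\,(x-y^{3a})\,\big(x-(\lambda_0+y^a)y^{3a}\big)=0.
\end{equation*}
On some \'etale neighborhood $X$ of the origin, there is a local system of rank $r$ on the complement of $B$ that is tame in codimension one but not tame on $X$. Moreover, there is a log resolution of $(X,B)$ with largest multiplicity $N=9a+1$, so that $rN\leq10(p-1)$.
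\end{proposition}

\begin{proof}
Consider the cover of degree $p$ with equation $y^3\varphi(w)=x$. It is finite and \'etale away from $yx(x-y^3)(x-\lambda y^3)=0$, and it is tame along the last three branches. We show that it is also tame along $y=0$.

Put $u=1/w$. Then
\begin{equation*}
1/\varphi=u\,Q(u)^2/P(u),\qquad P,Q\in R[u],\quad P(0)\in R^\times,
\end{equation*}
where $Q$ is the monic polynomial of degree $(p-1)/2$ whose roots are the values of $u$ at the non-zero points of the generic fiber of $\ker\mathsf V$. All of these points specialize to the origin, so $Q\equiv u^{(p-1)/2}\pmod y$. The derivative of $1/\varphi$ at $u=0$ is the square of the Hasse invariant, up to a unit. Hence $Q(0)$ has order $1$.

Since $(p-1)/2\geq2$, we get $Q(yv)\equiv Q(0)\pmod{y^2}$. Substitute $u=yv$ in the equation $xuQ(u)^2-y^3P(u)=0$ of the cover and divide by $y^3$. Modulo $y$, the result is
\begin{equation*}
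x\,(Q(0)/y)^2\,v-P(0)=0,
\end{equation*}
which has a simple root in $k(x)$. By Hensel's lemma, the cover has a point over $k(x)((y))$. The decomposition group along $y=0$ thus fixes one of the $p$ sheets, so its image in the symmetric group has order prime to $p$. This proves tameness along $y=0$.

Now pull the cover back by $y\mapsto y^a$. The new cover is \'etale away from $B$ and is still tame in codimension one. Consider the $y$-adic valuation of $k(x/y^{3a})((y))$, which is centered at the origin. The residue field of any place above it contains an inseparable extension, because the special fiber of $\varphi$ is purely inseparable. So the wild inertia group at this valuation acts non-trivially.

The geometric generic fiber of the cover can be identified with a fiber of $\mathsf V$, which is a torsor under $\ker\mathsf V\cong\bF_p$. The Galois group acts on it by affine maps. Their linear part is, up to sign, the character describing the action on $\ker\mathsf V$. This is a tame character over the strictly henselian ring $R$, with values in $\bF_p^\times$. After the substitution $y\mapsto y^a$, its values are $a$-th powers, so they lie in $\mu_r$. Also $-1\in\mu_r$, as $r$ is even.

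On a suitable \'etale neighborhood $X$, the monodromy group is therefore contained in $\bF_p\rtimes\mu_r$. The representation of this group induced from $\psi$ is faithful of dimension $r$. It gives the required local system.

Finally, $B$ is resolved near the origin by $3a$ successive blow-ups. Along the $j$-th exceptional curve, $y$ has order $1$ and each of the three other factors has order $j$. The largest multiplicity is $9a+1$, and $r(9a+1)=9(p-1)+r\leq 10(p-1)$.
\end{proof}

\subsection{}
Taking $r=p-1$ gives $N=10$, and taking $r=2$ gives $N<5p$. Thus the bound in Theorem \ref{main} has to grow linearly both in the rank and in the multiplicities. This completes the proof of Theorem \ref{introB}.

\section{Hyperplane arrangements and cones}

\subsection{}\label{plane}
Let $V\to\bA^2=\Spec(k[x_1,x_2])$ be an \'etale morphism from a variety that has exactly one point $v$ above the origin. Let $B$ be a non-empty finite union of lines through the origin, and let $\sF$ be a local system of rank $r$ on the complement of $B$ in $V$. The map $(x_1:x_2):V-\{v\}\to\bP^1$ is smooth. We consider the following condition:
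\begin{itemize}
\item[$(*)$] There is a finite, generically Galois cover $C\to\bP^1$ by a smooth connected curve such that the pull-back of $\sF$ is tame in codimension one on every component of $(V-\{v\})\times_{\bP^1}C$.
\end{itemize}
It holds with $C=\bP^1$ if $\sF$ is tame in codimension one on $V$.

\begin{proposition}\label{lines}
Under condition $(*)$, the restriction of $\sF$ to any line through the origin that is not contained in $B$ is tame at $v$.
\end{proposition}

\begin{proof}
Choose coordinates such that the given line is $x_1=0$ and such that $x_2=0$ is not contained in $B$. Then $B$ is the union of lines $x_1=\beta_jx_2$, with $\beta_1,\dots,\beta_b\in k^\times$. Let $s$ be the Swan conductor at $v$ of $\sF$ on the given line. Let $E$ be the exceptional curve of the blow-up of $V$ at $v$, and let $u_0\geq0$ bound the upper ramification breaks of $C\to\bP^1$.

For a power $q$ of $p$, let $V_q$ be the base change of $V$ by
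\begin{equation*}
\bA^2\longrightarrow\bA^2,\qquad(\theta,y)\longmapsto(\theta^qy,\ y^{q+1}).
\end{equation*}
We regard $V_q$ as a smooth relative curve over the $\theta$-line. The pull-back of $x_1-\beta_jx_2$ is $y(\theta-\beta_j^{1/q}y)^q$. So the inverse image of $B$ is supported on the $b+1$ lines
\begin{equation*}
y=0\qquad\text{and}\qquad y=\beta_j^{-1/q}\theta\quad(1\leq j\leq b).
\end{equation*}
Pass to the henselization of the $\theta$-line at $0$. The connected component of this inverse image through the point $(0,v)$ is a union of $b+1$ sections. We remove the other components, so that Theorem \ref{thmDL} applies.

On the special fiber, the map is $y\mapsto(0,y^{q+1})$. The Swan conductor there is $(q+1)s$, since $q+1$ is prime to $p$.

On the geometric generic fiber, $\theta$ is a non-zero constant. At $y=0$, the curve lifts to the blow-up of $V$. It meets $E$ transversally, at a point that is not on the strict transform of $B$. By \ref{hubc}, its Swan conductor there is at most $\sw_E\sF$.

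Let $K_j$ be the complete local field of the geometric generic fiber at $y=\beta_j^{-1/q}\theta$. Since $x_1/x_2=(\theta/y)^q$, it is purely inseparable over the complete local field of $\bP^1$ at $\beta_j$, taken after extension of the constants. Such an extension preserves the upper ramification filtration. So the extension $K'_j/K_j$ induced by $C$ has breaks at most $u_0$. By $(*)$, $\sF$ is tame over $K'_j$. Its slopes over $K_j$ are therefore at most $u_0$.

Theorem \ref{thmDL} now gives
\begin{equation*}
(q+1)s+r\leq(\sw_E\sF+r)+b\,r\,(u_0+1).
\end{equation*}
The right-hand side does not depend on $q$. Hence $s=0$.
\end{proof}

\begin{theorem}\label{arrangement}
Let $X$ be a smooth $k$-variety and $B$ a divisor that is \'etale locally the inverse image of a finite union of hyperplanes under an \'etale map to $\bA^n$. Every local system on $X-B$ that is tame in codimension one on $X$ is tame on $X$.
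\end{theorem}

\begin{proof}
The assertion is \'etale local, so we may assume that such a map $X\to\bA^n$ is given. Blowing up the intersections of the hyperplanes in order of increasing dimension gives a log resolution (\cite{DP}). By \ref{logres}, it suffices to prove tameness at the valuation $\ord_{W'}$, where $W$ is an intersection of codimension $c\geq2$ and $W'$ is a component of its inverse image in $X$.

Write $\bA^n=W\times\bA^c$, with coordinates $t_1,\dots,t_c$ on the second factor. Let $(w,\alpha,\beta)$ be a geometric generic point of $W'\times\bA^c\times\bA^c$, with values in an algebraically closed field $\kappa$. Pull $X$ back to the plane
\begin{equation*}
\bA^2_\kappa\longrightarrow W\times\bA^c,\qquad(x_1,x_2)\longmapsto(w,\ x_1\alpha+x_2\beta),
\end{equation*}
and shrink it around the point defined by $w$. The hyperplanes that do not contain $W$ disappear. The others cut out lines through the origin, whose generic points map to the generic points of these hyperplanes. So we are in the situation of \ref{plane} over $\kappa$, with a local system that is tame in codimension one.

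By Proposition \ref{lines}, it is tame on the line $x_2=0$. The completion of $k(X)$ at $\ord_{W'}$ is $\kappa_0((t_c))$, where $\kappa_0=k(W')(t_1/t_c,\dots,t_{c-1}/t_c)$. The line $x_2=0$ corresponds to the extension of constants $\kappa_0((t_c))\subseteq\kappa((t_c))$. We conclude by Lemma \ref{constant}.
\end{proof}

\begin{theorem}\label{cone}
Let $Z$ be a smooth projective $k$-variety of positive dimension, $L$ an ample line bundle on $Z$, and $X=\Spec(\bigoplus_{i\geq0}H^0(Z,L^i))$. Let $X'$ be an \'etale neighborhood of the vertex with a single point $o$ above it. Every local system $\sF$ on $X'-\{o\}$ is tame on $X'$.
\end{theorem}

\begin{proof}
The total space $Y$ of $L^{-1}$ is a log resolution of $X$, whose exceptional divisor is the zero section. By \ref{logres} and Lemma \ref{constant}, it suffices to show that $\sF$ is tame at the origin of the geometric generic fiber of $Y\to Z$. After extending $k$, it is enough to treat the fiber over an arbitrary closed point $z$. Pulling back to the normalization of a curve through $z$, we may assume that $Z$ is a curve.

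Take a large integer $d$ prime to $p$. Choose sections $x_1,x_2$ of $L^d$ without common zero, such that the divisor of $x_1$ is reduced and contains $z$. They define a finite map $\varphi:Z\to\bP^1$ that is \'etale above $x_1=0$. They also define a finite map $h:X\to\bA^2$ whose only point above the origin is the vertex. We may therefore shrink $X'$ to $X\times_{\bA^2}V$, with $V$ as in \ref{plane}.

Away from $o$, the map $h$ factors as
\begin{equation*}
X'-\{o\}\xrightarrow{\ h_1\ }(V-\{v\})\times_{\bP^1}Z\longrightarrow V-\{v\},
\end{equation*}
where $h_1$ is a $\mu_d$-torsor. Let $B$ be a non-empty finite union of lines through the origin that includes those above the branch points of $\varphi$, but not the line $x_1=0$. Then $\sG=h_*\sF$ is a local system away from $B$.

Let $C\to\bP^1$ be the Galois closure of $\varphi$. On $(V-\{v\})\times_{\bP^1}C$, the pull-back of $\sG$ is a direct sum of pull-backs of the local system $h_{1*}\sF$. It is thus unramified, and $\sG$ satisfies $(*)$.

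By Proposition \ref{lines}, $\sG$ is tame on the line $x_1=0$. The fiber of $Y$ over $z$ maps onto this line, and away from the origin $\sF$ is a direct summand of $h^*\sG$ on it. Hence $\sF$ is tame on this fiber.
\end{proof}

\end{document}
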